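\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Lo}{\mathcal{L}}
\newcommand{\Sl}{\mathcal{S}}
\newcommand{\Bh}{\mathcal{B}}
\def\d{\,\mathrm{d}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Exact order of Thurston's circle packing scheme]{The exact order of convergence of Thurston's circle packing approximation to the Riemann map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the order of convergence of Thurston's approximation of the Riemann map $f$ of a bounded simply connected domain by hexagonal packings of circles of radius $\eps$. The lattice domain is enclosed between two parallel domains, and the error is compared with the solution of a dual problem posed outside a boundary layer. On compact sets the error is at most a constant times the Dirichlet energy of $f$ in the layer of width $\eps$. The reverse inequality holds in every domain if the circles keep a fixed multiple of $\eps$ away from the boundary. In particular, the scheme is of first order in all Lipschitz domains. The best exponent valid for all domains is the root $t_*$ of $B(-t)=1-t$, where $B$ is the universal integral means spectrum, and we construct a domain in which the scheme of Rodin and Sullivan attains it. Known bounds for $B$ give $0.71<t_*<1$, and a recent one gives $t_*>0.8$. Up to the boundary layer the sharp exponent is $1/2$.
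\end{abstract}

\maketitle

\section{Introduction and main results}
We study the approximation of the following problem by circle packings: Given a bounded simply connected domain $\Omega\subset\CC$ and two points $z_0\neq z_1$ in $\Omega$, find the conformal map $f$ of $\Omega$ onto the unit disk $\DD$ with
\begin{align}\label{eq:model}
 f(z_0)=0,\qquad f(z_1)>0.
\end{align}
No regularity of $\partial\Omega$ is assumed. We write $d(z)={\rm dist}(z,\partial\Omega)$ and $d_0=d(z_0)$. The boundary layer of width $\delta<d_0$ and the corresponding parallel domain are
\begin{align*}
 \Sl^\delta=\{z\in\Omega: d(z)\leq\delta\},\qquad \Omega^\delta=\text{the component of }\Omega\setminus\Sl^\delta\text{ containing }z_0.
\end{align*}

In 1985 Thurston proposed the following scheme. Consider the triangular lattice with vertices $z_0+2\eps(\ZZ+e^{i\pi/3}\ZZ)$, which are the centers of a hexagonal packing of disks of radius $\eps$. We call a subcomplex $K$ of the lattice \emph{$M$-admissible} if its carrier $|K|$ is a closed topological disk, $z_0\in|K|\subset\Omega$, and $d(v)\leq M\eps$ for all boundary vertices $v$ of $K$. By the Koebe--Andreev--Thurston theorem there are circles $C_v\subset\overline\DD$, indexed by the vertices of $K$ and with disjoint interiors, such that adjacent circles touch and boundary circles touch $\partial\DD$. This \emph{maximal packing} is unique up to automorphisms of $\DD$, if its orientation is that of $K$; see \cite{Stephenson2005}. Let $c_v$ and $r_v$ be the Euclidean center and radius of $C_v$. The circle packing map $f_\eps:|K|\to\DD$ is the piecewise affine embedding with $f_\eps(v)=c_v$, where the packing is normalized such that $f_\eps$ satisfies \eqref{eq:model}.

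Rodin and Sullivan \cite{RodinSullivan1987} proved Thurston's conjecture that $f_\eps\to f$ locally uniformly. They choose $K$ as follows. The flower of a vertex consists of its closed disk, the six adjacent disks, and the six interstices between them. A vertex is inner if a lattice path joins it to $z_0$ through vertices whose flowers lie in $\Omega$. The complex is spanned by the inner vertices and their neighbors, and the neighbors which are not inner form its boundary. This \emph{Rodin--Sullivan complex} is $3$-admissible.

The proof in \cite{RodinSullivan1987} gives no rate. Rodin \cite{Rodin1989} bounded the error in terms of the constants $s_n$ of the hexagonal packing lemma, and He \cite{He1991} proved that $s_n=O(1/n)$. Together these results give the order $\eps^t$ on compact sets for $t<1/8$; see also \cite{DoyleHeRodin1994,HeRodin1993}. Convergence has since been shown for other combinatorics \cite{HeRodin1993,HeSchramm1996,Stephenson1990}, and, in the hexagonal case, for all derivatives \cite{HeSchramm1998}. Higher rates are available for circle patterns and related schemes whose boundary data are taken from a \emph{known} map that is holomorphic beyond the boundary \cite{Buecking2008,Buecking2016,Schramm1997}. Thurston's scheme uses no such data, and the circles near $\partial\Omega$ are distorted by an amount which does not tend to zero. To our knowledge its true order has not been determined, even for smooth domains.

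Our starting point is Schlottbom's analysis of a diffuse interface method for Poisson's equation \cite{Schlottbom2016}, which builds on \cite{Blair1973}. There, an irregular union of mesh cells is enclosed between two parallel domains, so that its own regularity is never needed. The energy error is then controlled by a thin layer, and a dual problem on a parallel domain squares this bound in a weaker norm. The same enclosure is available here. Since $\partial|K|\subset\Sl^{(M+1)\eps}$, every $M$-admissible complex satisfies
\begin{align}\label{eq:inclusion}
 \Omega^{(M+1)\eps}\subset|K|\subset\Omega.
\end{align}
This suggests that the interior error is the square of the energy norm of $f$ in the layer,
\begin{align*}
 A(\delta)=\int_{\Sl^\delta}|f'|^2\d x={\rm area}\,f(\Sl^\delta),
\end{align*}
where $\d x$ denotes area. Our first result confirms this as an upper bound.

\begin{theorem}\label{thm:main1}
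 Let $M\geq1$ and $0<\varrho<1$. There are $c,C>0$, depending only on $M$, $\varrho$ and $f(z_1)$, such that for $\eps\leq cd_0$ and every $M$-admissible complex
 \begin{align*}
  \sup_{|f(z)|\leq\varrho}|f_\eps(z)-f(z)|+\max_{|f(v)|\leq\varrho}\Big|\frac{r_v}{\eps|f'(v)|}-1\Big|\leq CA(\eps).
 \end{align*}
\end{theorem}

The second result shows that $A(\eps)$ is the correct quantity in each individual domain. We let $Q=\{|z-z_0|\leq d_0/4\}$, and note that $|f|\leq1/4$ on $Q$ by Schwarz's lemma.

\begin{theorem}\label{thm:main2}
 There are absolute constants $M_0,c_0>0$ such that the following holds for $\eps\leq cd_0$, where $c>0$ depends only on $M$ and $f(z_1)$.

 (i) If $K$ is $M$-admissible and $d(v)>M_0\eps$ for all its vertices, then $\sup_Q|f_\eps-f|\geq c_0A(\eps)$.

 (ii) There is a simply connected domain $\tilde\Omega$ with $\Omega^{5\eps}\subset\tilde\Omega\subset\Omega$ whose Riemann map $\tilde f$ and Rodin--Sullivan map $\tilde f_\eps$ satisfy $\sup_Q|\tilde f_\eps-\tilde f|\geq c_0A(\eps)$.
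\end{theorem}

The Rodin--Sullivan complex of $\Omega^{M_0\eps}$ satisfies the assumptions of (i) with $M=M_0+3$. For this choice the error is thus comparable to $A(\eps)$, in every domain and for all small $\eps$.

In order to express $A(\eps)$ as a power of $\eps$, we recall the integral means spectrum of a univalent function $g$ on $\DD$ and the universal spectrum,
\begin{align*}
 \beta_g(p)=\limsup_{r\to1}\frac{\log\int_0^{2\pi}|g'(re^{i\theta})|^p\d\theta}{|\log(1-r)|},\qquad B(p)=\sup_{g\text{ bounded}}\beta_g(p);
\end{align*}
see \cite{Makarov1999,Pommerenke1992}. The function $B$ is finite, convex and non-negative, and $B(0)=0$. Hence $t+B(-t)$ is continuous and strictly increasing for $t\geq0$, and there is a unique $t_*>0$ with
\begin{align}\label{eq:tstar}
 t_*+B(-t_*)=1.
\end{align}

\begin{theorem}\label{thm:main3}
 (i) If $\Omega$ is a Lipschitz domain, then $A(\eps)$ is comparable to $\eps$.

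 (ii) For every $\Omega$ and every $t<t_*$ we have $A(\eps)=O(\eps^t)$.

 (iii) There is a bounded simply connected domain, and a compact disk in it, on which the error of the Rodin--Sullivan map is not $O(\eps^t)$ for any $t>t_*$.
\end{theorem}

Thus $t_*$ is the exact universal order of Thurston's scheme. Since $B(-1)>0$ \cite[Chapter~8]{Pommerenke1992}, we have $t_*<1$, so that the scheme is not always of first order. Convexity gives $t_*\geq1/(1+B(-1))$. The bound $B(-1)\leq0.403$ of Hedenmalm and Shimorin \cite{HedenmalmShimorin2005} therefore yields $t_*>0.71$, and the bound $B(-1)<1/4$ of the recent preprint \cite{OpenAI2026}, see also \cite{BIPS2026}, yields $t_*>0.8$. These bounds are not used in our proofs.

Near the boundary the error can be larger. The last result holds uniformly up to the layer.

\begin{theorem}\label{thm:main4}
 There are $c,C,L>0$, depending only on $M$ and $f(z_1)$, such that for $\eps\leq cd_0$ and every $M$-admissible complex
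 \begin{align*}
  \sup_{\Omega^{L\eps}}|f_\eps-f|\leq C\sqrt{\eps/d_0}.
 \end{align*}
 The exponent $1/2$ cannot be increased. If $f'$ is bounded, the left-hand side is $O(\eps|\log\eps|)$.
\end{theorem}

Let us explain how the proofs relate to earlier ones. The equations for the radii are nonlinear, and we replace the C\'ea lemma of \cite{Schlottbom2016} by a comparison principle, which is a variant of the discrete Schwarz--Pick lemma of Beardon and Stephenson \cite{BeardonStephenson1991}. Taylor expansions of the angle sum and barrier functions were used for smooth boundary data in \cite{Buecking2016,Schramm1997}. The new ingredient is a barrier built from the solution $\psi_\delta$ of a dual problem. It absorbs an arbitrarily large mismatch in the layer, and a term quadratic in $\psi_\delta$ dominates the consistency error at all distances from an arbitrary boundary. We use neither quasiconformal compactness nor the hexagonal packing lemma.

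Section~\ref{sec:revisited} recalls the equations for the hyperbolic metric and for the packing. The dual problem and the perturbation of $\Omega$ on the continuous level are treated in Section~\ref{sec:continuous}. In Section~\ref{sec:radii} we estimate the curvatures of the circles, and in Section~\ref{sec:map} we pass to the map, which gives Theorem~\ref{thm:main1} and the estimates of Theorem~\ref{thm:main4}. Section~\ref{sec:sharp} contains the proofs of Theorems~\ref{thm:main2} and~\ref{thm:main3} and two examples. After the conclusions, an appendix collects three geometric lemmas.

\section{The hyperbolic metric and the maximal packing revisited}\label{sec:revisited}
Throughout, $c$ and $C$ are positive constants whose values may differ between occurrences. Unless stated otherwise they do not depend on $\Omega$, $K$ or $\eps$, and in Section~\ref{sec:continuous} they are absolute. We write $X\asymp Y$ if $cY\leq X\leq CY$. The domain $\Omega^\delta$ is simply connected, and its distance function is $d-\delta$. Hence $(\Omega^\delta)^{\delta'}=\Omega^{\delta+\delta'}$.

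Let $g=f^{-1}$. The density of the hyperbolic metric of $\Omega$ and its reciprocal are
\begin{align*}
 \lambda=\frac{2|f'|}{1-|f|^2},\qquad R=\frac1\lambda .
\end{align*}
By $\rho$ we denote the hyperbolic distance, in $\Omega$ or in $\DD$, and by $\Bh(a,r)$ hyperbolic balls.

\begin{lemma}\label{lem:koebe}
 We have $d/2\leq R\leq2d$, and
 \begin{align*}
  \Delta\log\lambda=\lambda^2,\qquad|\nabla\log\lambda|\leq2\lambda,\qquad|D^j\log\lambda|\leq C_j\lambda^j\quad(j\geq1).
 \end{align*}
\end{lemma}

These are the Koebe estimates, Liouville's equation and Bieberbach's inequality \cite[Chapter~1]{Pommerenke1992}. The last bound follows from interior elliptic estimates on the disk of radius $R(z)/4$ about $z$. In particular $|\nabla R|\leq2$, and $\log R$ is $2$-Lipschitz with respect to $\rho$.

The discrete counterpart of $R$ is
\begin{align}\label{eq:kappa}
 \kappa_v=\eps k_v,\qquad k_v=\frac{1-|c_v|^2+r_v^2}{2r_v}.
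\end{align}
Here $k_v$ is the hyperbolic curvature of $C_v$. It equals $1$ at boundary vertices, and $k_v=\coth h_v>1$ at interior vertices, where $h_v$ is the hyperbolic radius. In the hyperbolic triangle spanned by the centers of three mutually tangent circles, the angle $\alpha$ at the first center satisfies
\begin{align*}
 \sin^2\frac\alpha2=\frac{\sinh h_2\sinh h_3}{\sinh(h_1+h_2)\sinh(h_1+h_3)}=\frac{k_1^2-1}{(k_1+k_2)(k_1+k_3)}.
\end{align*}
By continuity, the last expression remains valid if $k_2$ or $k_3$ equals $1$. For $a\in\RR^6$, indexed cyclically, and $0\leq\tau<1$ we therefore define
\begin{align*}
 \Theta(a,\tau)=\sum_{j=1}^62\arcsin\sqrt{\frac{1-\tau}{(1+e^{a_j})(1+e^{a_{j+1}})}},
\end{align*}
which is strictly decreasing in each variable. Let $\omega=e^{i\pi/3}$, and set $\nabla_\eps w(v)=(w(v+2\eps\omega^j)-w(v))_{j=1}^6$. The angles at an interior vertex add up to $2\pi$, that is,
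\begin{align}\label{eq:packing}
 \Theta\big(\nabla_\eps\log\kappa(v),\,\eps^2\kappa_v^{-2}\big)=2\pi .
\end{align}

\begin{lemma}\label{lem:comparison}
 Let $I$ be a set of interior vertices of $K$, and let $\partial I$ be the set of their neighbors outside $I$. Let $w:I\cup\partial I\to\RR$ and $\tau:I\to[0,1)$ satisfy
 \begin{align*}
  \Theta(\nabla_\eps w,\tau)\geq2\pi\ \text{ on }I,\qquad\tau\geq\eps^2e^{-2w}\ \text{ on }I,\qquad w\geq\log\kappa\ \text{ on }\partial I.
 \end{align*}
 Then $w\geq\log\kappa$ on $I$. The same holds with all four inequalities reversed.
\end{lemma}
\begin{proof}
 Otherwise $\log\kappa-w$ has a positive maximum over $I\cup\partial I$ at some $v\in I$. There $\nabla_\eps\log\kappa\leq\nabla_\eps w$ componentwise, and $\eps^2\kappa_v^{-2}<\tau(v)$. Hence the left-hand side of \eqref{eq:packing} exceeds $\Theta(\nabla_\eps w(v),\tau(v))\geq2\pi$, a contradiction. For the reversed statement consider a negative minimum.
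\end{proof}

The next lemma shows that \eqref{eq:packing} is a second order discretization of $\Delta\log R+R^{-2}=0$.

\begin{lemma}\label{lem:consistency}
 Let $|D^jw|\leq C_1\ell^j$, $1\leq j\leq4$, on the closed disk of radius $2\eps$ about $v$, and let $0\leq\sigma\leq2\ell^2$. There are $c,C$ depending only on $C_1$ such that for $\eps\ell\leq c$
 \begin{align*}
  \big|\Theta(\nabla_\eps w(v),\eps^2\sigma)-2\pi+2\sqrt3\,\eps^2(\sigma+\Delta w(v))\big|\leq C\eps^4\ell^4 .
 \end{align*}
\end{lemma}
\begin{proof}
 Let $H(s)=\Theta(\nabla_sw(v),s^2\sigma)$ for $|s|\leq\eps$. Replacing $s$ by $-s$ shifts the index $j$ by three, so $H$ is even. Since $\Theta$ is smooth near the origin, the chain rule gives $|H^{(4)}|\leq C\ell^4$. It remains to expand $H$ to second order. The $j$-th angle equals $2\arcsin(e^\xi/2)=\frac\pi3+\frac2{\sqrt3}(\xi+\frac23\xi^2)+O(|\xi|^3)$, where
 \begin{align*}
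  \xi=-\tfrac12s^2\sigma-\tfrac14(a_j+a_{j+1})-\tfrac1{16}(a_j^2+a_{j+1}^2)+O(s^4),\qquad a=\nabla_sw(v).
 \end{align*}
 Summing over $j$, we obtain
 \begin{align*}
  H(s)=2\pi-2\sqrt3\,s^2\sigma-\frac1{\sqrt3}\sum_ja_j+\frac1{12\sqrt3}\sum_j(2a_ja_{j+1}-a_j^2)+O(|s|^3).
 \end{align*}
 Up to $O(|s|^3)$ we have $\sum a_j=6s^2\Delta w(v)$, $\sum a_j^2=12s^2|\nabla w(v)|^2$ and $\sum a_ja_{j+1}=6s^2|\nabla w(v)|^2$. Thus the quadratic terms cancel, and the assertion follows from Taylor's formula.
\end{proof}

\section{Perturbations involving $\Sl^\delta$}\label{sec:continuous}
We first work on the continuous level. The linearization of Liouville's equation is the self-adjoint operator $\Lo=-\Delta+2\lambda^2$, which satisfies the maximum principle \cite{GT2001}. The set $U_\delta=\{R>\delta\}$ is a version of the parallel domain adapted to $\Lo$. It is relatively compact in $\Omega$. Since $\log R$ is superharmonic, its components are simply connected, and hence regular for the Dirichlet problem. Our dual problem reads: Find $\psi_\delta$, continuous on the closure of each component of $U_\delta$, such that
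\begin{align}\label{eq:dual}
 \Lo\psi_\delta=0\quad\text{in }U_\delta,\qquad\psi_\delta=1\quad\text{in }\Omega\setminus U_\delta.
\end{align}
By the maximum principle, $0<\psi_\delta\leq1$, and $\psi_\delta$ is non-decreasing in $\delta$.

\begin{lemma}\label{lem:psi}
 For $0<\delta\leq\delta'$ we have
 \begin{align}
  |D^j\psi_\delta|&\leq C_j\lambda^j\psi_\delta&&\text{in }U_{2\delta},\label{eq:harnack}\\
  c\,\delta\lambda\leq\psi_\delta&\leq(\delta\lambda)^{5/9}&&\text{in }\overline{U_\delta},\label{eq:pointwise}\\
  c\,(\delta/\delta')\,\psi_{\delta'}\leq\psi_\delta&\leq(\delta/\delta')^{5/9}\psi_{\delta'}&&\text{in }U_{\delta'}.\label{eq:doubling}
 \end{align}
\end{lemma}
\begin{proof}
 For $z\in U_{2\delta}$ we have $R(z)/2<R<3R(z)/2$ on the disk of radius $R(z)/4$ about $z$, so this disk lies in $U_\delta$. Harnack's inequality and interior estimates give \eqref{eq:harnack}.

 For $y=(\delta\lambda)^{5/9}$, Lemma~\ref{lem:koebe} yields $\Delta y\leq(\frac59+\frac{100}{81})\lambda^2y\leq2\lambda^2y$. Since $y=1$ on $\partial U_\delta$, the upper bound in \eqref{eq:pointwise} follows.

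 For the lower bound we differentiate Liouville's equation. For each unit vector $\xi$, the function $\frac\delta2\partial_\xi\log\lambda$ is annihilated by $\Lo$ and is at most $1$ on $\partial U_\delta$. Hence $\psi_\delta\geq\frac\delta2|\nabla\log\lambda|$ in $U_\delta$. Let $z\in U_{2\delta}$, and let $D$ be the disk of radius $R(z)/8$ about $z$. Since
 \begin{align*}
  \int_{\partial D}\partial_n\log\lambda\d s=\int_D\lambda^2\d x\geq c,
 \end{align*}
 there is a point on $\partial D$ where $|\nabla\log\lambda|\geq c\lambda(z)$. Harnack's inequality gives $\psi_\delta(z)\geq c\delta\lambda(z)$. This is the lower bound in $U_{2\delta}$, and $\psi_\delta\geq\psi_{\delta/2}$ extends it to $\overline{U_\delta}$.

 Finally, \eqref{eq:doubling} holds on $\partial U_{\delta'}$ by \eqref{eq:pointwise}, and then in $U_{\delta'}$ by the maximum principle.
\end{proof}

The dual solution measures the energy of $f$ in the layer.

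\begin{lemma}\label{lem:energy}
 For $0<\delta\leq\delta'\leq d_0/8$ we have $A(\delta)\asymp\psi_\delta(z_0)$. In particular $A(\delta)\geq c\,\delta/d_0$, and
 \begin{align}\label{eq:doublingA}
  c\,(\delta/\delta')A(\delta')\leq A(\delta)\leq C(\delta/\delta')^{5/9}A(\delta').
 \end{align}
\end{lemma}
\begin{proof}
 The operator $\lambda^{-2}\Lo$ is $2$ minus the hyperbolic Laplacian. Its Green kernel is $\Gamma(\rho)$ with $\Gamma(s)=\frac1{2\pi}(\cosh s\,\log\coth\frac s2-1)$. This kernel is positive, has total mass $1/2$, and satisfies $\Gamma(s)\asymp e^{-2s}$ for $s\geq1/4$. Let
 \begin{align*}
  y_\delta(z)=\int_{\{R\leq\delta\}}\Gamma(\rho(z,\cdot))\,\lambda^2\d x .
 \end{align*}
 Then $y_\delta\leq1/2$, $\Lo y_\delta\geq0$ in $\Omega$, and $\Lo y_\delta=0$ in $U_\delta$. If $R(z)\leq\delta$, then $R\leq2\delta$ on $\Bh(z,1/4)$, so that $y_{2\delta}(z)\geq c$. The maximum principle therefore gives $2y_\delta\leq\psi_\delta\leq Cy_{2\delta}$.

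 If $\delta\leq R(z_0)/2$, then $\rho(z_0,\cdot)\geq1/4$ on $\{R\leq\delta\}$, and there $\Gamma(\rho(z_0,\cdot))\lambda^2\asymp|f'|^2$. Since $\{R\leq\delta/2\}\subset\Sl^\delta\subset\{R\leq2\delta\}$, we obtain for $\delta\leq d_0/8$
 \begin{align*}
  c\,\psi_{\delta/4}(z_0)\leq c\,y_{\delta/2}(z_0)\leq A(\delta)\leq Cy_{2\delta}(z_0)\leq C\psi_{2\delta}(z_0).
 \end{align*}
 All assertions now follow from Lemma~\ref{lem:psi}.
\end{proof}

Estimates for the Riemann maps of nearby domains go back to Warschawski \cite{Warschawski1950}. We need the following two-sided one.

\begin{theorem}\label{thm:continuous}
 Let $\delta\leq d_0/16$, and let $\Omega'$ be simply connected with $\Omega^\delta\subset\Omega'\subset\Omega$. Then
 \begin{align*}
  0\leq\log\frac{R(z_0)}{R_{\Omega'}(z_0)}\leq CA(\delta).
 \end{align*}
 If $\Omega'=\Omega^\delta$, the logarithm is at least $A(\delta)/2\pi$.
\end{theorem}
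\begin{proof}
 By Schwarz's lemma $\eta=\log(R/R_{\Omega'})\geq0$, and $\Delta\eta=\lambda^2(e^{2\eta}-1)$ shows that $\Lo\eta\leq0$. Let $U$ be the component of $U_{4\delta}$ containing $z_0$. On $\overline U$ we have $d\geq2\delta$. Hence $\overline U\subset\Omega^\delta$, and $R_{\Omega'}\geq(d-\delta)/2\geq R/8$ there. It follows that $\eta\leq\psi_{4\delta}\log8$ in $U$, and Lemmas~\ref{lem:psi} and~\ref{lem:energy} give the upper bound.

 The domain $f(\Omega^\delta)$ has conformal radius $e^{-\eta(z_0)}$ at the origin, so its area is at least $\pi e^{-2\eta(z_0)}$. It is disjoint from $f(\Sl^\delta)$, whence $A(\delta)\leq\pi(1-e^{-2\eta(z_0)})\leq2\pi\eta(z_0)$.
\end{proof}

\section{Curvature estimates involving $|K|$}\label{sec:radii}
We now replace the parallel domain by the lattice domain. Near $\partial|K|$ the scheme is not consistent, and we only know that $\kappa/R$ is bounded above and below, with constants that grow with the width of the layer. The barrier must therefore admit an arbitrarily large amplitude $b$ without forcing a wider layer. This is the reason for the logarithm in \eqref{eq:barrier}.

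\begin{theorem}\label{thm:curvature}
 There are $L,C$ depending only on $M$ such that, for every $M$-admissible complex and every vertex with $R(v)>L\eps$,
 \begin{align*}
  |\log(\kappa_v/R(v))|\leq C\psi_\eps(v).
 \end{align*}
\end{theorem}
\begin{proof}
 Let $\delta=N\eps$ with $N\geq\max\{M,4\}$ to be chosen, let $\psi=\psi_\delta$, and let $I$ be the set of vertices of $K$ with $R>4\delta$. These are interior vertices, because $R\leq2M\eps$ at boundary vertices. On the closed disk of radius $2\eps$ about $v\in I$ we have $R\geq\frac34R(v)>3\delta$. For $b\geq1$ we define
 \begin{align}\label{eq:barrier}
  \chi=\psi-\tfrac12\psi^2,\qquad\phi=\tfrac12\log(1+b\chi),\qquad\gamma=\frac{b\chi}{1+b\chi}=1-e^{-2\phi}.
 \end{align}
 Note that $\psi/2\leq\chi\leq\min\{\psi,1/2\}$. We proceed in three steps.

 (i) \emph{The differential inequality.} By \eqref{eq:dual},
 \begin{align*}
  \Delta\chi=2\lambda^2\psi-2\lambda^2\psi^2-|\nabla\psi|^2\leq2\lambda^2\chi-\lambda^2\psi^2\quad\text{in }U_\delta.
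 \end{align*}
 Using the concavity of the logarithm and $b/(1+b\chi)\geq2/3$, we obtain
 \begin{align}\label{eq:phi}
  \Delta\phi\leq\frac{b\Delta\chi}{2(1+b\chi)}\leq\lambda^2\gamma-\tfrac13\lambda^2\psi^2.
 \end{align}
 Moreover, \eqref{eq:harnack} gives $|D^j\chi|\leq C\lambda^j\chi$ in $U_{2\delta}$ for $1\leq j\leq4$. Hence $|D^j\phi|\leq C\lambda^j$ there, with an absolute constant which, in particular, does not depend on $b$.

 (ii) \emph{The choice of $N$.} Let $w_\pm=\log R\pm\phi$ and $\sigma_\pm=\lambda^2(1\mp\gamma)$. Then $0\leq\sigma_\pm\leq2\lambda^2$ and $\sigma_+=e^{-2w_+}$. Also $\sigma_-\leq e^{-2w_-}$, because $1+\gamma\leq(1-\gamma)^{-1}$. By Liouville's equation and \eqref{eq:phi},
 \begin{align*}
  \pm(\sigma_\pm+\Delta w_\pm)=\Delta\phi-\lambda^2\gamma\leq-\tfrac13\lambda^2\psi^2.
 \end{align*}
 We apply Lemma~\ref{lem:consistency} at $v\in I$ with $\ell=\lambda(v)<1/(4N\eps)$, and use $\psi\geq cN\eps\lambda$ from \eqref{eq:pointwise}. This gives
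 \begin{align*}
  \pm\big(\Theta(\nabla_\eps w_\pm,\eps^2\sigma_\pm)-2\pi\big)\geq\tfrac2{\sqrt3}\eps^2\lambda^2\psi^2-C\eps^4\lambda^4\geq(cN^2-C)\eps^4\lambda^4\quad\text{on }I.
 \end{align*}
 We fix $N$ so large that Lemma~\ref{lem:consistency} applies and the right-hand side is positive. This choice does not depend on $b$.

 (iii) \emph{The choice of $b$.} At $u\in\partial I$ we have $3\delta<R(u)\leq4\delta$, and so $d(u)\leq8N\eps$. The segment from $u$ to a nearest point of $\partial\Omega$ leaves $|K|$. Following the triangles which it meets, we find a path of at most $CN$ edges of $K$ from $u$ to a boundary vertex. Lemma~\ref{lem:ring} yields $1\leq k_u\leq C(N)$, and thus $|\log(\kappa_u/R(u))|\leq C(N)$. On the other hand, $\chi(u)\geq c$ by \eqref{eq:pointwise}. For $b=b(N)$ large enough we therefore have $w_-\leq\log\kappa\leq w_+$ on $\partial I$.

 Lemma~\ref{lem:comparison} extends these inequalities to $I$. Since $\phi\leq b\psi_\delta/2\leq CbN\psi_\eps$ by \eqref{eq:doubling}, the theorem holds with $L=4N$.
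\end{proof}

Changing the sign of the quadratic term produces a barrier for the lower bound.

\begin{theorem}\label{thm:curvature_lower}
 There is an absolute constant $N_0$ with the following property. If $\delta\geq N_0\eps$, and $K$ is an admissible complex with $R>4\delta$ at all vertices, then $\kappa_v\leq R(v)e^{-\psi_\delta(v)/16}$ for all vertices $v$.
\end{theorem}
\begin{proof}
 Let $\psi=\psi_\delta$, $\phi=(\psi+\psi^2)/16\leq\psi/8$, $w=\log R-\phi$ and $\sigma=e^{-2w}\leq2\lambda^2$. By \eqref{eq:dual} we have $\Delta\phi\geq\lambda^2(2\phi+\psi^2/8)$. Since $e^x-1-x\leq x^2$ for $0\leq x\leq1$,
 \begin{align*}
  \sigma+\Delta w=\lambda^2(e^{2\phi}-1)-\Delta\phi\leq\lambda^2(4\phi^2-\psi^2/8)\leq-\lambda^2\psi^2/16.
 \end{align*}
 As in step (ii) above, $\Theta(\nabla_\eps w,\eps^2\sigma)\geq2\pi$ at all interior vertices if $N_0$ is large. At boundary vertices $\kappa=\eps\leq e^w$. Lemma~\ref{lem:comparison} gives $\kappa\leq e^w\leq Re^{-\psi/16}$.
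\end{proof}

\section{The circle packing map}\label{sec:map}
In this section $K$ is $M$-admissible, and constants may depend on $M$ and $f(z_1)$. We first show that $f_\eps$ is almost an isometry of the hyperbolic metrics.

\begin{lemma}\label{lem:differential}
 Let $L$ be sufficiently large. If $z$ lies in a triangle of $K$ and $R(z)\geq L\eps$, then for each vertex $v$ of this triangle and each $\xi\in\CC$
 \begin{align*}
  \frac{r_v}\eps=\frac{1-|f_\eps(z)|^2}{2R(z)}\big(1+O(\psi_\eps(z))\big),\qquad
  \frac{2|Df_\eps\,\xi|}{1-|f_\eps(z)|^2}=\lambda(z)|\xi|\big(1+O(\psi_\eps(z))\big),
 \end{align*}
 where $Df_\eps$ is the differential on this triangle.
\end{lemma}
\begin{proof}
 Let $\eta=\psi_\eps(z)$. By \eqref{eq:pointwise} we have $c\eps\lambda(z)\leq\eta\leq L^{-5/9}$. Theorem~\ref{thm:curvature}, \eqref{eq:harnack} and $|\nabla R|\leq2$ give $\kappa_v=R(z)(1+O(\eta))$, and in particular $1/k_v\leq C\eta$. Since $r_v^2\leq1-|c_v|^2$, \eqref{eq:kappa} shows first that $r_v\leq(1-|c_v|^2)/k_v$, and then that
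 \begin{align*}
  r_v=\frac{1-|c_v|^2}{2k_v}\big(1+O(\eta)\big).
 \end{align*}
 The image triangle has side lengths $r_u+r_v$. Hence $1-|x|^2$ is constant on it up to a factor $1+O(\eta)$, which proves the first formula. Consequently the second formula holds if $\xi$ is one of the three edges. These three values determine the quadratic form $|Df_\eps\,\xi|^2$, and the formula follows for all $\xi$.
\end{proof}

Next we add up the local errors along a geodesic. An error committed at distance $j$ from $z_0$ turns out to be damped by the factor $e^{-j}$.

\begin{theorem}\label{thm:geodesic}
 Let $L$ be sufficiently large and $\eps\leq cd_0$. Assume that $R\geq L\eps$ on the hyperbolic geodesic from $z_0$ to $z$. Let $n=\lfloor\rho(z_0,z)\rfloor$, and let $\zeta_j$ be the point of the geodesic at distance $j$ from $z_0$. Then $z\in|K|$ and
 \begin{align*}
  |f_\eps(z)-f(z)|\leq C\sum_{j=0}^ne^{-j}\psi_\eps(\zeta_j).
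 \end{align*}
\end{theorem}
\begin{proof}
 Let $\eta_j=\psi_\eps(\zeta_j)\leq L^{-5/9}$, $F=f_\eps\circ g$ and $w=f(z)$.

 (i) \emph{Local isometries.} On the balls $\Bh(\zeta_j,5)$ we have $R\geq e^{-10}L\eps$. Their union is connected, so it lies in $|K|$ by \eqref{eq:inclusion}. By \eqref{eq:harnack}, $\psi_\eps\asymp\eta_j$ on $\Bh(\zeta_j,5)$. Lemmas~\ref{lem:differential} and~\ref{lem:rigidity} provide automorphisms $T_j$ of $\DD$ with
 \begin{align}\label{eq:Tj}
  \rho(F(x),T_j(x))\leq C\eta_j\quad\text{for }x\in\Bh(f(\zeta_j),2).
 \end{align}
 We choose $T_0$ independently of $z$.

 (ii) \emph{Composition.} For this step we conjugate by a rotation and assume that $w\geq0$. Let $P$ be the hyperbolic translation by unit length along the real axis, so that $f(\zeta_j)=P^j(0)$. For $1\leq j\leq n$, \eqref{eq:Tj} shows that the automorphism $S_j=P^{-j}T_{j-1}^{-1}T_jP^j$ moves the points of $\Bh(0,1)$ by at most $C\eta_j$. Hence $|S_j(x)-x|\leq C\eta_j$ on all of $\DD$. We set
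 \begin{align*}
  x_j=P^{-j}(w)\in[0,1),\qquad y_j=P^{-j}T_j^{-1}F(w),
 \end{align*}
 and observe that $x_{j-1}=P(x_j)$ and $y_{j-1}=PS_j(y_j)$. The coordinate $Z(x)=(1-x)/(1+x)$ maps $\DD$ onto the right half-plane and satisfies $Z\circ P=Z/e$. Let $E_j=|Z(y_j)-Z(x_j)|$. By \eqref{eq:Tj}, $E_n\leq C\eta_n\leq1$. If $E_j\leq1$, then $|Z(y_j)|\leq2$, so that $|1+y_j|\geq2/3$ and $|Z(S_jy_j)-Z(y_j)|\leq C\eta_j$. Therefore
 \begin{align*}
  E_{j-1}\leq(E_j+C\eta_j)/e\leq1 .
 \end{align*}
 By downward induction, and since $Z^{-1}$ is $2$-Lipschitz on the right half-plane,
 \begin{align}\label{eq:chain}
  |T_0^{-1}f_\eps(z)-f(z)|=|y_0-x_0|\leq2E_0\leq C\sum_{j=0}^ne^{-j}\eta_j.
 \end{align}

 (iii) \emph{Normalization.} For $z=z_0$, \eqref{eq:chain} gives $|T_0^{-1}(0)|\leq C\eta_0$. Thus $T_0^{-1}(x)=e^{i\theta}x+O(\eta_0)$ uniformly in $\DD$, for some $\theta$. As $\eps\leq cd_0$, we may also take $z=z_1$ in \eqref{eq:chain}, and by \eqref{eq:harnack} the right-hand side is then at most $C\eta_0$. Since $f_\eps(z_1)$ and $f(z_1)$ are both positive, $e^{i\theta}=1+O(\eta_0)$. Hence $T_0^{-1}$ can be omitted in \eqref{eq:chain}.
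\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
 The set $\{|f|\leq\varrho\}$ is a closed hyperbolic ball about $z_0$. On it we have $R\geq cd_0$ and, by \eqref{eq:harnack} and Lemma~\ref{lem:energy}, $\psi_\eps\leq CA(\eps)$. Theorem~\ref{thm:geodesic} gives the estimate for $f_\eps-f$. The estimate for $r_v$ then follows from Lemma~\ref{lem:differential} with $z=v$, because $|f'|=(1-|f|^2)/2R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main4}]
 By Lemma~\ref{lem:geodesic}, Theorem~\ref{thm:geodesic} applies to all $z\in\Omega^{L\eps}$ once $L$ has been enlarged. Let $h=\eps/d_0$. Since $\lambda(\zeta_j)\leq e^{2j}\lambda(z_0)$, \eqref{eq:pointwise} yields
 \begin{align*}
  |f_\eps(z)-f(z)|\leq C\sum_{j\geq0}e^{-j}\min\{1,(he^{2j})^{5/9}\}\leq C\sqrt h .
 \end{align*}
 Here we split the sum at $e^{2j}=1/h$ and used $5/9>1/2$.

 Now let $|f'|\leq m$. The function $y=\cosh\rho(z_0,\cdot)=(1+|f|^2)/(1-|f|^2)$ satisfies $\Lo y=0$, and $y\geq\lambda/2m=1/(2m\eps)$ on $\partial U_\eps$. Hence $\psi_\eps(\zeta_j)\leq\min\{1,2m\eps e^j\}$, and the sum is $O(\eps|\log\eps|)$. The sharpness of the exponent $1/2$ is shown in Example~\ref{ex:slit}.
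\end{proof}

\section{Lower bounds, exponents and examples}\label{sec:sharp}
\begin{proof}[Proof of Theorem~\ref{thm:main2}(i)]
 Let $\delta=N\eps$ with $N\geq N_0$, and $M_0=8N$, so that Theorem~\ref{thm:curvature_lower} applies. We write $E=\sup_Q|f_\eps-f|$, $p=\psi_\delta(z_0)$ and $h=\eps/d_0$. The constants below are absolute and do not depend on $N$.

 Let $D=\{|f|\leq1/20\}$. By Koebe's growth theorem, $|z-z_0|\leq\frac29d_0$ on $D$. For small $h$, every triangle meeting $D$ therefore lies in $Q\subset|K|$, and $\psi_\delta\geq cp$ on $Q$. If $v$ is a vertex and $z$ a point of such a triangle, then \eqref{eq:kappa} gives
 \begin{align*}
  \frac{r_v}\eps\geq\frac{1-|c_v|^2}{2\kappa_v}\geq\frac{1-|f(v)|^2-2E}{2R(v)}\,e^{cp}\geq q\,|f'(z)|,\qquad q=\max\{0,1+cp-CE-Ch\}.
 \end{align*}
 The centers of three mutually tangent circles span the area $\sqrt{r_1r_2r_3(r_1+r_2+r_3)}\geq\sqrt3\min_ir_i^2$, and a lattice triangle has area $\sqrt3\eps^2$. Thus the Jacobian of $f_\eps$ is at least $q^2|f'|^2$ on $D$. Since $f_\eps$ is injective and $|f_\eps|\leq1/20+E$ on $D$, a comparison of areas yields $q\leq1+20E$, that is, $cp\leq CE+Ch$. By \eqref{eq:pointwise} we have $p\geq cNh$. We fix $N$ so large that the term $Ch$ can be absorbed, and obtain $E\geq cp\geq c\,\psi_\eps(z_0)\geq cA(\eps)$.
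\end{proof}

For the Rodin--Sullivan complex we exploit that different domains can produce the same packing. By a lattice polygon we mean a Jordan domain which contains $z_0$ and is bounded by lattice edges.

\begin{lemma}\label{lem:blind}
 Let $G$ be a lattice polygon containing the flower of $z_0$. Then all simply connected domains between $G^{0.7\eps}$ and $G$ have the same Rodin--Sullivan complex.
\end{lemma}
\begin{proof}
 If the flower of $v$ lies in $G$, then no edge of $\partial G$ meets the six closed triangles at $v$. Disjoint simplices of the lattice are at least $\sqrt3\eps$ apart, and the flower lies within distance $\eps$ of these triangles. Hence its distance from $\partial G$ is at least $(\sqrt3-1)\eps>0.7\eps$. The flowers of the inner vertices of $G$ form a connected set containing $z_0$, so they lie in $G^{0.7\eps}$. Thus all the domains in question have the same inner vertices.
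\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}(ii)]
 Let $G$ be the interior of the carrier of the Rodin--Sullivan complex of $\Omega$. By \eqref{eq:inclusion}, $\Omega^{4\eps}\subset G\subset\Omega$. We mark quantities belonging to other domains by subscripts, and evaluate $R$ at $z_0$. For $N\geq1$ we have $G^{N\eps}\subset\Omega^{N\eps}$. Theorem~\ref{thm:continuous} and \eqref{eq:doublingA}, used for both $G$ and $\Omega$, give
 \begin{align*}
  CN\,A_G(\eps/2)\geq\log\frac{R_G}{R_{G^{N\eps}}}\geq\log\frac{R}{R_{\Omega^{N\eps}}}-\log\frac R{R_G}\geq(cN^{5/9}-C)A(\eps).
 \end{align*}
 Fixing a large absolute $N$, we obtain $A_G(\eps/2)\geq cA(\eps)$. Let $G'=G^{\eps/2}$. By Theorem~\ref{thm:continuous} again, $\log(R_G/R_{G'})\geq cA(\eps)$. Since $|f'(z_0)|=1/2R$, Cauchy's estimate yields
 \begin{align*}
  \sup_Q|f_{G'}-f_G|\geq\frac{d_0}4\big(|f_{G'}'(z_0)|-|f_G'(z_0)|\big)\geq cA(\eps).
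 \end{align*}
 By Lemma~\ref{lem:blind}, $G$ and $G'$ have the same Rodin--Sullivan map. Hence one of them can serve as $\tilde\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main3}]
 In this proof constants may depend on the domain.

 (i) The lower bound is contained in Lemma~\ref{lem:energy}. For the upper bound we use an inner variation, cf.\ \cite{SavareSchimperna2002}. In a Lipschitz chart with inward direction $\nu_i$ we have $d(z+s\nu_i)\geq d(z)+cs$ for $z$ near $\partial\Omega$ and small $s>0$. Let $X=\sum\varphi_i\nu_i$, where the $\varphi_i\geq0$ are smooth, are supported in the charts, sum to one near $\partial\Omega$, and vanish on $\{|f|\leq1/2\}$. For small $s$, the diffeomorphism $\Phi={\rm id}+sX$ then maps $W=\{|f|>1/2\}$ into $W\setminus\Sl^{cs}$. The function $\theta=\arg f$ minimizes the Dirichlet integral on the ring $W$ among multivalued functions with period $2\pi$, and the minimum is $2\pi\log2$. Therefore
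 \begin{align*}
  \int_W|\nabla\theta|^2\d x\leq\int_W|\nabla(\theta\circ\Phi)|^2\d x\leq(1+Cs)\int_{W\setminus\Sl^{cs}}|\nabla\theta|^2\d x.
 \end{align*}
 Since $|f'|\leq|\nabla\theta|$, this gives $A(cs)\leq Cs$.

 (ii) We have $R(g(w))=\frac12(1-|w|^2)|g'(w)|$, and $A(\eps)$ lies between the areas of $\{R\circ g\leq\eps/2\}$ and $\{R\circ g\leq2\eps\}$. Let $J(t)=\int_\DD(R\circ g)^{-t}\d x$. If $0<t<t_*$, then $t+\beta_g(-t)<1$ by \eqref{eq:tstar}. Hence $J(t)<\infty$, and Chebyshev's inequality gives $A(\eps)=O(\eps^t)$.

 (iii) We begin with a converse of (ii). If $A(\eps)=O(\eps^t)$ and $0<s<t$, then $J(s)<\infty$. The circular means of the subharmonic function $|g'|^{-s}$ increase with the radius $r$, so they are $O((1-r)^{s-1})$. Consequently,
 \begin{align}\label{eq:converse}
  s<t\ \text{ and }\ s+\beta_g(-s)>1\quad\text{imply that }A(\eps)/\eps^t\text{ is unbounded as }\eps\to0.
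 \end{align}

 (iiia) Let $t>t_*$, and let $Y$ be a compact subset of $\Omega$. We claim that there is a simply connected $\Omega'$ with $Y\cup\{z_0\}\subset\Omega'\subset\Omega$ for which $A_{\Omega'}(\eps)/\eps^t$ is unbounded. Choose $s\in(t_*,t)$ and a univalent $g_0$ with $g_0(0)=0$, $|g_0|<1/2$ and $s+\beta_{g_0}(-s)>1$. The root transform $g_m(w)=g_0(w^m)^{1/m}$ is univalent. Its image is relatively compact in $\DD$, and contains any given compact subset of $\DD$ if $m$ is large. For fixed $m$ we have $|(g\circ g_m)'(w)|\asymp|g_0'(w^m)|$ on $|w|>1/2$. Hence $g\circ g_m$ has the same spectrum as $g_0$, and by \eqref{eq:converse} we may take $\Omega'=g(g_m(\DD))$.

 (iiib) Let $z_0=0$, $z_1=1/2$, $\Omega_0=\DD$, $V_0=\{|z|<3/4\}$ and $t_n=t_*+1/(n+1)$. Suppose that $V_n$ and $\Omega_n$ are simply connected, with $V_0\subset V_n$ and $\overline{V_n}\subset\Omega_n$. By (iiia) there is $\Omega'$ with $\overline{V_n}\subset\Omega'\subset\Omega_n$ for which $A_{\Omega'}(\eps)/\eps^{t_n}$ is unbounded. We choose $\eps=\eps_n<1/(n+1)$ such that Theorem~\ref{thm:main2}(ii) applies to $\Omega'$, and such that
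 \begin{align*}
  V_n\subset(\Omega')^{5\eps},\qquad c_0A_{\Omega'}(\eps)\geq2\eps^{t_n}.
 \end{align*}
 Let $\Omega_{n+1}\in\{G,G^{\eps/2}\}$ be the domain found in the proof of that theorem. We set $V_{n+1}=\Omega_{n+1}^\eta$ with $0<\eta\leq\eps/5$, so that $V_n\subset G^{0.7\eps}\subset V_{n+1}$. By Lemma~\ref{lem:blind}, all simply connected domains between $V_{n+1}$ and $\Omega_{n+1}$ have the same Rodin--Sullivan map for $\eps_n$. By Carath\'eodory's kernel theorem, we can take $\eta$ so small that their Riemann maps differ from that of $\Omega_{n+1}$ by at most $\eps_n^{t_n}$ on $\{|z|\leq1/4\}$. For each of these domains, the error on this disk is then at least $\eps_n^{t_n}$.

 The increasing union $\bigcup_nV_n$ is simply connected, and it lies between $V_{n+1}$ and $\Omega_{n+1}$ for every $n$. It is the required domain.
\end{proof}

We close this section with two explicit examples for the Rodin--Sullivan complex.

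\begin{example}\label{ex:hexagon}
 Let $\Omega$ be the regular hexagon with vertices $\omega^j$, and let $z_0=0$, $z_1=1/2$. For $\eps=1/(2m)$ with large $m\in\ZZ$ it is a lattice polygon, and $\Omega^{\eps/2}=\mu\Omega$ with $\mu=1-\eps/\sqrt3$. The two hexagons have the same packing by Lemma~\ref{lem:blind}, while their Riemann maps $f(z)$ and $f(z/\mu)$ differ by at least $c\eps$ on $\{|z|\leq1/8\}$. By symmetry, the normalizations do not depend on the choice of $z_1>0$. After rescaling, we see that the error for $\Omega$ on $\{|z|\leq1/4\}$ is at least $c\eps$ for one of the radii $\eps$ and $\eps/\mu$. Thus the first order cannot be improved for this fixed convex domain.
\end{example}

\begin{example}\label{ex:slit}
 Let $\Omega_s=\DD\setminus[s,1)$, $z_0=0$ and $z_1=1/4$. With $q(z)=z/(1+z)^2$, the Riemann map $f_{(s)}$ of $\Omega_s$ is given by
 \begin{align*}
  \frac{1-f_{(s)}(z)}{1+f_{(s)}(z)}=\sqrt{1-q(z)/q(s)}.
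 \end{align*}
 Let $\eps=1/(4m)$ with large $m\in\ZZ$, and let $s=1/2$, $s'=s+\eps/2$. A flower meets the real axis, if at all, in an interval whose endpoints are odd multiples of $\eps$, whereas $s$ is an even multiple. Hence $\Omega_s$ and $\Omega_{s'}$ have the same packing. For fixed $L$, the point $z=s-2L\eps$ lies in both parallel domains at distance $L\eps$, and $|f_{(s)}(z)-f_{(s')}(z)|\geq c(L)\sqrt\eps$. So the error is at least of order $\sqrt\eps$ in one of the two domains. Therefore no estimate as in Theorem~\ref{thm:main4}, with constants independent of $\Omega$, holds with a larger exponent.
\end{example}

\section{Conclusions}\label{sec:conclusion}
We have treated Thurston's scheme as a perturbation of the domain within a layer of width comparable to $\eps$. Its interior error is governed by the energy $A(\eps)$ of the Riemann map in that layer. This gives first order in Lipschitz domains, the exact exponent $t_*$ in the class of all bounded simply connected domains, and the exact exponent $1/2$ up to the layer. The numerical value of $t_*$ is not known, but by \eqref{eq:tstar} its computation is now a question about univalent functions alone.

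For the unmodified Rodin--Sullivan complex, our lower bounds concern nearby domains or subsequences of $\eps$. We do not claim a lower bound for every $\eps$ in every fixed domain, because a favorable position of the lattice may cause cancellations. It also remains open whether the same rates hold for other combinatorics, where the symmetry behind Lemma~\ref{lem:consistency} is absent.

\begin{thebibliography}{99}

\bibitem{BeardonStephenson1991}
A.~F. Beardon and K.~Stephenson.
\newblock The Schwarz--Pick lemma for circle packings.
\newblock {\em Illinois J. Math.}, 35:577--606, 1991.

\bibitem{BIPS2026}
I.~Binder, O.~Ivrii, I.~Prause, and S.~Smirnov.
\newblock Brennan's conjecture and the universal integral means spectrum.
\newblock arXiv:2610.23853, 2026.

\bibitem{Blair1973}
J.~J. Blair.
\newblock Bounds for the change in the solutions of second order elliptic PDE's when the boundary is perturbed.
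\newblock {\em SIAM J. Appl. Math.}, 24:277--285, 1973.

\bibitem{Buecking2008}
U.~B\"ucking.
\newblock Approximation of conformal mappings by circle patterns.
\newblock {\em Geom. Dedicata}, 137:163--197, 2008.

\bibitem{Buecking2016}
U.~B\"ucking.
\newblock Approximation of conformal mappings using conformally equivalent triangular lattices.
\newblock In {\em Advances in Discrete Differential Geometry}. Springer, Berlin, 2016.

\bibitem{DoyleHeRodin1994}
P.~Doyle, Z.-X. He, and B.~Rodin.
\newblock Second derivatives of circle packings and conformal mappings.
\newblock {\em Discrete Comput. Geom.}, 11:35--49, 1994.

\bibitem{GT2001}
D.~Gilbarg and N.~S. Trudinger.
\newblock {\em Elliptic Partial Differential Equations of Second Order}.
\newblock Springer, Berlin, 2001.

\bibitem{He1991}
Z.-X. He.
\newblock An estimate for hexagonal circle packings.
\newblock {\em J. Differential Geom.}, 33:395--412, 1991.

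\bibitem{HeRodin1993}
Z.-X. He and B.~Rodin.
\newblock Convergence of circle packings of finite valence to Riemann mappings.
\newblock {\em Comm. Anal. Geom.}, 1:31--41, 1993.

\bibitem{HeSchramm1996}
Z.-X. He and O.~Schramm.
\newblock On the convergence of circle packings to the Riemann map.
\newblock {\em Invent. Math.}, 125:285--305, 1996.

\bibitem{HeSchramm1998}
Z.-X. He and O.~Schramm.
\newblock The $C^\infty$-convergence of hexagonal disk packings to the Riemann map.
\newblock {\em Acta Math.}, 180:219--245, 1998.

\bibitem{HedenmalmShimorin2005}
H.~Hedenmalm and S.~Shimorin.
\newblock Weighted Bergman spaces and the integral means spectrum of conformal mappings.
\newblock {\em Duke Math. J.}, 127:341--393, 2005.

\bibitem{John1961}
F.~John.
\newblock Rotation and strain.
\newblock {\em Comm. Pure Appl. Math.}, 14:391--413, 1961.

\bibitem{Makarov1999}
N.~G. Makarov.
\newblock Fine structure of harmonic measure.
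\newblock {\em St. Petersburg Math. J.}, 10:217--268, 1999.

\bibitem{OpenAI2026}
OpenAI.
\newblock A strict inverse-first-power bound for univalent functions.
\newblock Preprint, \url{github.com/openai/math}, September 2026.

\bibitem{Pommerenke1992}
Ch.~Pommerenke.
\newblock {\em Boundary Behaviour of Conformal Maps}.
\newblock Springer, Berlin, 1992.

\bibitem{Rodin1989}
B.~Rodin.
\newblock Schwarz's lemma for circle packings. II.
\newblock {\em J. Differential Geom.}, 30:539--554, 1989.

\bibitem{RodinSullivan1987}
B.~Rodin and D.~Sullivan.
\newblock The convergence of circle packings to the Riemann mapping.
\newblock {\em J. Differential Geom.}, 26:349--360, 1987.

\bibitem{SavareSchimperna2002}
G.~Savar\'e and G.~Schimperna.
\newblock Domain perturbations and estimates for the solutions of second order elliptic equations.
\newblock {\em J. Math. Pures Appl.}, 81:1071--1112, 2002.

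\bibitem{Schlottbom2016}
M.~Schlottbom.
\newblock Error analysis of a diffuse interface method for elliptic problems with Dirichlet boundary conditions.
\newblock arXiv:1507.08814, 2015.

\bibitem{Schramm1997}
O.~Schramm.
\newblock Circle patterns with the combinatorics of the square grid.
\newblock {\em Duke Math. J.}, 86:347--389, 1997.

\bibitem{Stephenson1990}
K.~Stephenson.
\newblock Circle packings in the approximation of conformal mappings.
\newblock {\em Bull. Amer. Math. Soc.}, 23:407--415, 1990.

\bibitem{Stephenson2005}
K.~Stephenson.
\newblock {\em Introduction to Circle Packing}.
\newblock Cambridge University Press, Cambridge, 2005.

\bibitem{Warschawski1950}
S.~E. Warschawski.
\newblock On the degree of variation in conformal mapping of variable regions.
\newblock {\em Trans. Amer. Math. Soc.}, 69:335--356, 1950.

\end{thebibliography}

\appendix
\section{Basic properties of packings and hyperbolic distances}
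All constants in this appendix are absolute. The ring lemma of \cite{RodinSullivan1987} states that, if six circles with disjoint interiors surround a circle of radius $r$ in a closed chain of tangencies, then each of them has radius at least $cr$. We need a hyperbolic version which includes boundary circles.

\begin{lemma}\label{lem:ring}
 If $u$ and $v$ are adjacent vertices of $K$, then $k_u\leq Ck_v$.
\end{lemma}
\begin{proof}
 The curvatures are invariant under automorphisms of $\DD$. If $v$ is interior, we may assume that $c_v=0$. Then \eqref{eq:kappa} and the ring lemma give $k_u\leq1/r_u\leq C/r_v\leq2Ck_v$.

 If $v$ is a boundary vertex, we pass to the upper half-plane such that $C_v$ becomes the line at height one. Its neighbors form a chain of circles with radii $s_0,\ldots,s_m\leq1/2$, $m\leq5$, which touch this line from below. The first and the last are boundary circles, so $s_0=s_m=1/2$. The points of contact of two of the circles with the line are at least $2\sqrt{s_is_j}$ apart, with equality for consecutive circles. Hence
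 \begin{align*}
  \sqrt{s_is_j}\leq\sum_{l=i}^{j-1}\sqrt{s_ls_{l+1}}\quad\text{for }i<j.
 \end{align*}
 Let $\theta=1/36$. If $j\geq i+2$, it is impossible that $s_l\leq\theta\min\{s_i,s_j\}$ for all $i<l<j$, since the sum would then be at most $\frac56\sqrt{s_is_j}$. Now suppose that some $s_l\leq\theta^5/2$. At most three other radii differ from $1/2$, so one of the intervals $(\theta^{p+1}/2,\theta^p/2]$, $1\leq p\leq4$, contains no radius. The maximal block of consecutive radii at most $\theta^{p+1}/2$ around $s_l$ then gives the impossible configuration. Thus $s_l>\theta^5/2$ for all $l$, and the curvatures $(1-s_l)/s_l$ are bounded.
\end{proof}

The following is a simple hyperbolic case of John's rigidity theorem \cite{John1961}.

\begin{lemma}\label{lem:rigidity}
 Let $F:\Bh(a,5)\to\DD$ be a piecewise smooth, orientation preserving embedding whose differential changes hyperbolic lengths by factors in $[(1+\eta)^{-1},1+\eta]$, where $\eta\leq c$. Then there is an automorphism $T$ of $\DD$ with $\rho(F(x),T(x))\leq C\eta$ for all $x\in\Bh(a,2)$.
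\end{lemma}
\begin{proof}
 Both $F$ and $F^{-1}$ increase the lengths of curves at most by the factor $1+\eta$. Lifting geodesics from $F(a)$, we see that the image of $F$ contains the convex ball $\Bh(F(a),4)$, which in turn contains $F(\Bh(a,2))$. Hence
 \begin{align*}
  |\rho(F(x),F(y))-\rho(x,y)|\leq C\eta\quad\text{for }x,y\in\Bh(a,2).
 \end{align*}
 Let $p_1,p_2,p_3$ be the vertices of an equilateral triangle of side one centered at $a$. A non-degenerate triangle depends smoothly on its side lengths, up to isometry. So there is an isometry $T$ with $\rho(F(p_i),T(p_i))\leq C\eta$, and
 \begin{align*}
  |\cosh\rho(T^{-1}F(x),p_i)-\cosh\rho(x,p_i)|\leq C\eta\quad\text{for }x\in\Bh(a,2),\ i=1,2,3.
 \end{align*}
 In the hyperboloid model, the three functions $\cosh\rho(\cdot,p_i)$ are linear coordinates of the ambient space. Therefore $\rho(T^{-1}F(x),x)\leq C\eta$. For small $\eta$, a comparison of winding numbers shows that $T$ preserves orientation.
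\end{proof}

\begin{lemma}\label{lem:geodesic}
 If $z\in\Omega^\delta$, then $d\geq c\delta$ on the hyperbolic geodesic from $z_0$ to $z$.
\end{lemma}
\begin{proof}
 Let $\zeta$ be an inner point of the geodesic. We choose a conformal map $\tilde g$ of $\DD$ onto $\Omega$ with $\tilde g(0)=\zeta$ for which the geodesic is the image of a real interval. By \cite[Corollary~4.18]{Pommerenke1992}, each arc of $\partial\DD$ of length $\pi/2$ contains the endpoint of a radius whose image under $\tilde g$ has length at most $Cd(\zeta)$. We take one such radius in the upper and one in the lower half of $\DD$. Their images together separate $z_0$ from $z$, and so they meet the connected set $\Omega^\delta$ in some point $y$. Thus $\delta<d(y)\leq d(\zeta)+|y-\zeta|\leq Cd(\zeta)$.
\end{proof}

\end{document}
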